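\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\ls}[1]{(\!(#1)\!)}
\newcommand{\tdim}{\dim_{\perp}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title[Fractal flats and measure rigidity]{Fractal flats and the failure of measure rigidity over function fields}
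\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $F$ be a finite field and $n \geq 3$. Einsiedler, Lindenstrauss and Mohammadi proved that an ergodic measure of positive entropy for the diagonal action on $\SL_n(F\ls{1/t})/\SL_n(F[t])$ is almost homogeneous. The function field form of a conjecture of Furstenberg, Katok--Spatzier and Margulis would make the entropy hypothesis superfluous. We disprove it for all $F$ and $n$, by constructing continuum many disjoint compact invariant sets that contain no homogeneous subset, and on which the action is free modulo the centre. The construction also applies to cocompact lattices coming from division algebras, and to irreducible lattices in products of two trees. In the cocompact case it produces flats of the Bruhat--Tits building that are aperiodic substitution tilings.
\end{abstract}

\maketitle

\section{Introduction}

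Let $\Gamma$ be a lattice in a locally compact group $G$, and let $A \leq G$ be a closed abelian subgroup. A probability measure on $G/\Gamma$ is \textbf{homogeneous} if it is the $\Sigma$-invariant measure on a closed orbit of a closed subgroup $\Sigma \leq G$. If moreover $A/(A \cap \Sigma)$ is compact, then the average of the $A$-translates of that measure is called \textbf{almost homogeneous}. A conjecture going back to Furstenberg, Katok--Spatzier~\cite{KS} and Margulis~\cite{Mar00} predicts that for $n \geq 3$, every ergodic probability measure for the diagonal group acting on $\SL_n(\RR)/\SL_n(\ZZ)$ is homogeneous. Einsiedler--Katok--Lindenstrauss~\cite{EKL} proved this when some diagonal element has positive entropy. Under the same hypothesis, Einsiedler--Lindenstrauss--Mohammadi~\cite{ELM} proved that such a measure on $\SL_n(F\ls{1/t})/\SL_n(F[t])$, where $F$ is a finite field, is almost homogeneous. The function field form of the conjecture is the assertion that this remains true in zero entropy. We shall show that it is false.

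The following notation is used throughout. Let $F$ be a finite field of order $q$ and characteristic $p$, let $K = F(t)$, and let $S$ be one of the sets of places $\{\infty\}$ or $\{0, \infty\}$. Let $R$ be the ring of $S$-integers, namely $F[t]$ or $F[t, t^{-1}]$, and let $k = \prod_{v \in S} K_v$. For an integer $n \geq 2$, we set $G = \SL_n(k)$ and denote by $A$ its full diagonal subgroup. The \textbf{rank} is $\rho = |S|(n-1)$; our results are of interest when $\rho \geq 2$. Let $\cD$ be either the matrix algebra $\Mat_n(K)$, or a central division $K$-algebra of degree $n$ that is split at the places of $S$. We identify $k \otimes_K \cD$ with $\Mat_n(k)$. Given an $R$-order $\cO \subset \cD$, the group $\Gamma = \cO \cap G$ is a lattice in $G$, and we set $X = G/\Gamma$. The basic example is $\Gamma = \SL_n(F[t])$. If $\cD$ is a division algebra, then $X$ is compact.

\begin{thm}\label{thm:main}
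Every non-empty open subset of $X$ meets continuum many pairwise disjoint compact $A$-invariant sets $Y \subset X$, each of which has the following properties.
\begin{enumerate}[label=(\roman*)]
\item The stabilizer in $A$ of every point of $Y$ is the finite group of scalar matrices contained in $\Gamma$.
\item Every element of $A$ has topological entropy zero on $Y$.
\item If $\Sigma \leq G$ is a closed subgroup such that $A/(A \cap \Sigma)$ is compact, then $Y$ contains no closed $\Sigma$-orbit.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:measures}
For every finite field $F$ and every $n \geq 3$, the diagonal action on $\SL_n(F\ls{1/t})/\SL_n(F[t])$ has continuum many ergodic invariant probability measures, with pairwise disjoint compact supports, that are not almost homogeneous. It also has continuum many compact minimal sets that are not orbits. The same holds for every space $X$ as above.
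\end{cor}

The statement on minimal sets concerns the topological side of the problem. Over $\RR$, the conjecture of Cassels--Swinnerton-Dyer and Margulis asserts that bounded $A$-orbits are compact; see \cite{AW} for its relation to minimal sets. Over function fields, subgroups defined over subfields of $k$ already provide bounded orbits that are not compact. Such subgroups are the reason for the word \emph{almost} in \cite{ELM}. They have an abelian precursor in the work of Kitchens--Schmidt~\cite{KiSc} and Einsiedler~\cite{Ein} on algebraic actions on zero-dimensional groups. By assertion~(iii), allowing for them does not repair the conjecture. By assertion~(i), the orbits in $Y$ are not periodic in any direction.

The closest precedent that we know of is the disproof of the $t$-adic Littlewood conjecture in characteristic~$3$ by Adiceam--Nesharim--Lunnon~\cite{ANL}, which has since been extended to other odd characteristics (see for instance \cite{GR}). Those authors show, with the help of a computer, that the number wall of the paperfolding sequence is an automatic tiling. This yields unexpected bounded trajectories in the case $n = 2$, $S = \{0, \infty\}$ and $\cD = \Mat_2(K)$. We are not aware of an earlier counterexample to measure rigidity for the full diagonal group of a simple group of higher rank, nor of one on a compact space $X$ or in characteristic~$2$. In characteristic zero, Maucourant~\cite{Mau} found non-homogeneous orbit closures for certain proper subgroups of the diagonal group.

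\medskip
The idea behind Theorem~\ref{thm:main} comes from the work of Caprace--Vast~\cite{CV}. They discovered that certain irreducible lattices in products of two trees, built from linear algebra over $F$, have flats that are both non-periodic and self-similar. Their substitutions have length $p$, and reflect the Frobenius endomorphism. Relations between $p^j$-th powers of generators had also been found in quaternionic lattices by Bondarenko--Bondarenko~\cite{BoBo}. Now an $A$-orbit in $X$ describes a maximal flat of the Bruhat--Tits building of $G$, viewed modulo $\Gamma$. A self-similar flat displays so few patterns that its orbit closure has entropy zero. We therefore look for self-similar flats for $\Gamma$, with the additional requirement that none of their limits be periodic.

To state the resulting analogue of the theorem of Caprace--Vast, we need some more notation. Let $O \subset k$ be the product of the valuation rings, and let $\varpi \in O$ have component $1/t$ at $\infty$ and, if $0 \in S$, component $t$ at $0$. For $m \geq 1$, let
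$$B_m = \{ u \in \SL_n(O) \mid \text{all off-diagonal entries of $u$ lie in } \varpi^m O\}.$$
This is a compact open subgroup of $G$ containing $A_0 = A \cap \SL_n(O)$. The matrices of $A$ whose entries are, at each place, powers of the component of $\varpi$ form a complement to $A_0$. We parametrize it by an isomorphism $\alpha \mapsto a_\alpha$ from $\ZZ^\rho$. Every $y \in X$ then defines a \textbf{tiling of resolution $m$},
$$\cT_y \colon \ZZ^\rho \to B_m \backslash X, \qquad \alpha \mapsto B_m a_\alpha y,$$
which has finitely many colours if $X$ is compact. As in \cite{CV}, a tiling $\cT$ is \textbf{invariant under a substitution} of length $d \geq 2$ if $\cT(d\alpha + \beta)$, for $\alpha \in \ZZ^\rho$ and $\beta \in \{0, \dots, d-1\}^\rho$, is a function of $\cT(\alpha)$ and $\beta$ alone.

\begin{thm}\label{thm:fractal}
Suppose that $\cD$ is a division algebra. For a suitable maximal order $\cO$, there is a compact $A$-invariant set $Y \subset X$ satisfying (i), (ii) and (iii), with the following additional property. For every sufficiently large $m$, there is a point $y \in Y$ whose tiling of resolution $m$ is invariant under a substitution and has no non-zero period.
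\end{thm}

For $n = 2$ and $S = \{0, \infty\}$, these are fractal planes in a product of two trees. For $S = \{\infty\}$, they are fractal apartments in a building of type $\tilde A_{n-1}$.

Each set $Y$ consists of flats that are defined over all the members of a decreasing sequence of subfields of $k$. These subfields are obtained by iterating a polynomial of prime degree $\ell \neq p$, which takes the place of Frobenius. To make $Y$ compact and non-empty, we need a division algebra that descends to all of them. As in the treatment of arithmetic lattices in \cite{CV}, the prime $\ell$ is a primitive prime divisor, and non-periodicity comes from a coprimality argument: here, a base change of degree $\ell > n$ cannot remove the ramification of a field extension of degree at most $n$.

\section{Towers of division algebras}\label{sec:towers}

We use the classification of central simple algebras over a global function field by their local invariants $\inv_v \in \QQ/\ZZ$, see \cite[\S\S31--32]{Rei}. Two algebras of the same degree with the same invariants are isomorphic. Every finitely supported family of invariants with sum zero belongs to a central division algebra, whose degree is the least common multiple of their orders. Under a finite extension of the centre, each invariant is multiplied by the local degree.

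Given $\zeta$ in the algebraic closure $\Fbar$, we write $[\zeta]$ for the place of a rational function field $F(s)$ defined by the minimal polynomial of $\zeta$. We set $t_0 = t$, and
$$t_1 = t^n \quad \text{if } \cD = \Mat_n(K), \qquad\qquad t_1 = t \quad \text{otherwise}.$$

\begin{lem}\label{lem:first}
There is a central division algebra $D$ over $F(t_1)$, split at the places below $S$, such that $K \otimes_{F(t_1)} D \cong \cD$.
\end{lem}

\begin{proof}
Only the case $\cD = \Mat_n(K)$ requires an argument. Write $n = p^a n'$ with $n'$ prime to $p$, and let $r$ be a power of $q$ with $r \equiv 1 \bmod n'$. Let $\zeta_1$ and $\zeta_2$ generate the multiplicative groups of $\FF_r$ and $\FF_{r^2}$ respectively. Let $D$ be the division algebra with invariant $1/n$ at $[\zeta_1]$, invariant $-1/n$ at $[\zeta_2]$, and all other invariants zero. It has degree $n$ and is split at $0$ and $\infty$.

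By Kummer theory, the polynomial $T^{n'} - \zeta_j$ is irreducible over $F(\zeta_j)$. Hence $[\zeta_j]$ is inert in the extension $F(t^{p^a})$ of $F(t_1)$, which has degree $n'$. The field $K$ is purely inseparable of degree $p^a$ over $F(t^{p^a})$. Thus the local degree of $K/F(t_1)$ above $[\zeta_j]$ is $n$, and $K$ splits $D$.
\end{proof}

Fix a finite field $E \supset F$ such that every ramified place of this algebra is of the form $[\zeta]$ with $\zeta \in E$. By Zsigmondy's theorem~\cite{Zs}, for every large $j$ there is a prime modulo which $|E|$ has multiplicative order $nj$. We may therefore fix a prime $\ell \neq p$ such that
\begin{equation}\label{eq:ell}
\ell > 2n^2 \qquad \text{and} \qquad n \text{ divides the order of $|E|$ modulo } \ell.
\end{equation}
In particular $\ell \equiv 1 \bmod n$, and $\ell$ does not divide $|E| - 1$. Define
$$\pi(s) = s^\ell + 1 \quad \text{if } S = \{\infty\}, \qquad\qquad \pi(s) = s^\ell \quad \text{if } S = \{0, \infty\},$$
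and set $t_{i+1} = \pi(t_i)$ for $i \geq 1$. For $i \geq 0$, let $K_i = F(t_i)$ and $N_i = [K : K_i]$. Thus $N_{i+1} = \ell N_i$ for $i \geq 1$.

Every $v \in S$ is totally ramified over $K_i$. We denote the place below it by the same letter, and the completion there by $K_{i,v}$. The closure of $K_i$ in $k$ is $k_i = \prod_{v \in S} K_{i,v}$. Since $[K_v : K_{i,v}] = N_i$, the fields $K$ and $K_{i,v}$ are linearly disjoint over $K_i$, so that
\begin{equation}\label{eq:disjoint}
k_i \otimes_{K_i} K = k \qquad \text{and} \qquad K \cap K_{i,v} = K_i.
\end{equation}

A \textbf{$K_i$-form} is a central simple $K_i$-subalgebra $D \subset \cD$ of degree $n$ that is split at the places of $S$. It satisfies $K \otimes_{K_i} D = \cD$. The algebra $\cD$ itself is a $K_0$-form. For $i \geq 1$, a $K_i$-form is \textbf{admissible} if it is a division algebra, and all its ramified places are of the form $[\zeta]$ with $\zeta \in E$. Lemma~\ref{lem:first} provides an admissible $K_1$-form.

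\begin{prop}\label{prop:descent}
Every admissible $K_i$-form $D$ contains an admissible $K_{i+1}$-form $D'$ such that $\inv_{[\pi(\zeta)]} D' = \inv_{[\zeta]} D$ for all $\zeta \in E$.
\end{prop}

\begin{proof}
Since $\ell$ does not divide $|E|-1$, the polynomial $\pi$ induces a permutation of $E$. That permutation commutes with the Galois group of $E/F$, so $F(\pi(\zeta)) = F(\zeta)$ for all $\zeta \in E$. Hence there is a central division $K_{i+1}$-algebra $D'$ of degree $n$ with the stated invariants, and with invariant zero at all other places. It is split at $S$, because $\pi(0) = 0$ when $0 \in S$. It suffices to show that $K_i \otimes_{K_{i+1}} D'$ has the same invariants as $D$.

Both algebras are split at any place that does not lie above some $[\pi(\zeta)]$ with $\zeta \in E$. Now fix $\zeta \in E$. If $\zeta = 0$, then $[0]$ is the only place above $[\pi(\zeta)]$. Its local degree is $\ell \equiv 1 \bmod n$, so the invariants agree there.

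If $\zeta \neq 0$, then the places above $[\pi(\zeta)]$ are the $[\zeta \mu]$ with $\mu^\ell = 1$, and $K_i/K_{i+1}$ is unramified at each of them. For $\mu = 1$ the local degree is $1$, and the invariants agree. For $\mu \neq 1$, the residue field $F(\zeta\mu)$ contains $\pi(\zeta)$, hence equals $F(\zeta, \mu)$. The local degree is thus the order of $|F(\zeta)|$ modulo $\ell$. As $|E|$ is a power of $|F(\zeta)|$, this is a multiple of $n$ by \eqref{eq:ell}. Therefore $K_i \otimes_{K_{i+1}} D'$ is split at $[\zeta\mu]$. So is $D$, since $\zeta\mu \notin E$.
\end{proof}

A \textbf{tower} is a sequence $D_1 \supset D_2 \supset \cdots$ in which $D_i$ is a $K_i$-form and a division algebra. We have just shown that towers exist.

\begin{example}
For $\Gamma = \SL_3(\FF_2[t])$, one may take $t_1 = t^3$ and let $D_1$ be ramified at $t_1^2 + t_1 + 1$ and $t_1^4 + t_1 + 1$. Then $E = \FF_{16}$. Since $16$ has order $9$ modulo $19$, one may continue with $t_{i+1} = t_i^{19} + 1$.
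\end{example}

\section{Flats defined over subfields}\label{sec:flats}

Let $e_1, \dots, e_n \in \Mat_n(k)$ be the diagonal matrix units. The \textbf{frame} of $g \in G$ is the tuple of idempotents $(g^{-1} e_1 g, \dots, g^{-1} e_n g)$. Two elements of $G$ have the same frame if and only if they lie in the same coset $Ag$.

Given a $K_i$-form $D$, we denote its $k_i$-span in $\Mat_n(k)$ by $\widehat D$, and we set $H(D) = \widehat D \cap G$. Thus $\widehat D \cong \Mat_n(k_i)$ and $H(D) \cong \SL_n(k_i)$. We define
$$Z(D) = \{ g \in G \mid \text{the frame of $g$ is contained in } \widehat D\} \qquad \text{and} \qquad Y(D) = Z(D)\Gamma/\Gamma.$$
The set $Y(D) \subset X$ is $A$-invariant, and depends only on the $\Gamma$-conjugacy class of $D$. Note that $Y(\cD) = X$.

\begin{lem}\label{lem:Y}
Let $D$ be a $K_i$-form.
\begin{enumerate}[label=(\roman*)]
\item $Z(D)$ is non-empty, and $Z(D) = A g H(D)$ for every $g \in Z(D)$.
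\item If $D$ is a division algebra and $g \in Z(D)$, there are a finite set $C \subset A$ and a compact set $\Omega \subset H(D)$ with $Y(D) = A_0 C g \Omega \Gamma/\Gamma$. In particular $Y(D)$ is compact.
\item If $D' \subset D$ is a $K_{i+1}$-form, then the sets $Y(x^{-1} D' x)$ with $x \in D^*$ are contained in $Y(D)$, and their union is dense in it.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Over any field, the group $\SL_n$ acts transitively by conjugation on the ordered $n$-tuples of non-zero orthogonal idempotents of $\Mat_n$. Applying this over the fields $K_v$ shows that $Z(D)$ is non-empty. Applying it over the fields $K_{i,v}$ gives the second assertion.

(ii) The intersection $D \cap \cO$ is an order of $D$ over the ring of $S$-integers of $K_i$. Since $D$ is a division algebra, the group $\SL_1(D)$ is anisotropic. Hence its $S$-arithmetic subgroup $D \cap \Gamma$ is cocompact in $H(D)$, see \cite[\S I.3.2]{Mar91}. On the other hand, the group $A' = A \cap \SL_n(k_i)$ satisfies $g^{-1} A' g \leq H(D)$, and $A_0 A'$ has finite index in $A$. The assertion now follows from (i).

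(iii) The inclusions are clear. Let $g \in Z(D)$. By (i), we may write $g = g' h$ with $g' \in Z(D')$ and $h \in H(D)$. Since $D$ is dense in $\widehat D$, we can choose $x \in D^*$ close to $h$, and then a diagonal matrix $w$ close to $1$ with $\det(wx) = 1$. The element $w g' x$ is close to $g$ and belongs to $Z(x^{-1} D' x)$.
\end{proof}

The \textbf{limit set} of a tower $(D_i)$ is
$$Y = \bigcap_{i \geq 1} Y(D_i).$$
It is $A$-invariant. As a decreasing intersection of non-empty compact sets, it is compact and non-empty. The next proposition is the main step of the argument.

\begin{prop}\label{prop:irrational}
Let $g\Gamma$ belong to the limit set of a tower. If $x \in \cD$ is such that $g x g^{-1}$ is diagonal, then $x \in K$.
\end{prop}

\begin{proof}
Let $L = K[x]$ and $r = \dim_K L$. For $v \in S$, the $K_v$-span of $L$ in $\Mat_n(K_v)$ is a unital subalgebra of the span of the frame of $g$. It therefore has a basis of $r$ orthogonal idempotents, each of which is a sum of members of that frame at $v$. In particular $r \leq n$, and the minimal polynomial of $x$ over $K$ is separable. Say that $L$ \emph{splits} over a field containing $K$ if it becomes a product of $r$ copies of that field after extension of scalars. By Hensel's lemma,
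\begin{equation}\label{eq:split}
L \text{ splits over } \Fbar\ls{t-c} \text{ for all but finitely many } c \in \Fbar.
\end{equation}

We claim that for every $i \geq 1$, there is a separable field extension $L_i/K_i$ of degree $r$, in which the places of $S$ split completely, such that $L \cong K \otimes_{K_i} L_i$.

Fix $i$. Replacing $g$ by $g\gamma$ and $x$ by $\gamma^{-1} x \gamma$ for a suitable $\gamma \in \Gamma$ does not change the isomorphism type of $L$, so we may assume that $g \in Z(D_i)$. Choose a $K_i$-basis of $D_i$. It is also a $K$-basis of $\cD$ and a $K_v$-basis of $\Mat_n(K_v)$. With respect to it, the subspace $K_v L$ is spanned by vectors with coordinates in $K$. It is also spanned by vectors with coordinates in $K_{i,v}$, namely the idempotents above. Its reduced row echelon basis is unique, so it has coordinates in $K \cap K_{i,v}$, which is $K_i$ by \eqref{eq:disjoint}. Setting $L_i = L \cap D_i$, we obtain
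$$L = K \otimes_{K_i} L_i \qquad \text{and} \qquad K_{i,v} \otimes_{K_i} L_i \cong K_{i,v}^{\,r} \quad \text{for all } v \in S.$$
Finally, $L_i$ is a field, since it is a commutative subalgebra of the division algebra $D_i$. This proves the claim.

Suppose now that $r \geq 2$. As $\infty$ splits completely in $L_i$, the field of constants of $L_i$ is $F$. By the Riemann--Hurwitz formula, the extension $L_i/K_i$ is ramified at some place. That place is not in $S$, so it is of the form $[b]$ with $b \in \Fbar$, and $b \neq 0$ if $0 \in S$. Write $L_i = K_i[T]/(f)$. Then $f$ does not split over $\Fbar\ls{t_i - b}$.

Let $b' \in \Fbar$ be a non-zero preimage of $b$ under the $(i-1)$-st iterate of $\pi$, and let $c \in \Fbar$ be a point at which the polynomial $t_1$ takes the value $b'$. Consider the extensions
$$\Fbar\ls{t_i - b} \subset \Fbar\ls{t_1 - b'} \subset \Fbar\ls{t - c}.$$
The degree of the first one is a power of $\ell$. The second one is purely inseparable, because $b' \neq 0$. Any root of $f$ in the largest field is separable over the smallest one, so it lies in the middle field. Its degree is then a power of $\ell$ that is at most $r \leq n < \ell$, so it lies in the smallest field. We conclude that $L$ does not split over $\Fbar\ls{t-c}$.

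It remains to observe that the number of such points $b'$ tends to infinity with $i$, uniformly in $b$. If $0 \in S$, there are $\ell^{i-1}$ of them. If $S = \{\infty\}$, then every point of $\Fbar$ has $\ell$ preimages under $\pi$, except for $1$, whose only preimage is $0$. Hence every point has at least $\ell$ preimages under $\pi \circ \pi$. In both cases we have contradicted \eqref{eq:split}. Thus $r = 1$.
\end{proof}

\begin{cor}\label{cor:free}
The limit set of a tower satisfies assertion (i) of Theorem~\ref{thm:main}.
\end{cor}

\begin{proof}
If $a \in A$ fixes a point $g\Gamma$ of the limit set, apply Proposition~\ref{prop:irrational} to $g^{-1} a g \in \Gamma$.
\end{proof}

\begin{cor}\label{cor:disjoint}
If the limit sets of two towers $(D_i)$ and $(D'_i)$ meet, then $Y(D_i) = Y(D'_i)$ for all $i$.
\end{cor}

\begin{proof}
Let $g\Gamma$ be a common point, and fix $i$. There are $\Gamma$-conjugates $D$ of $D_i$ and $D'$ of $D'_i$ such that $g \in Z(D) \cap Z(D')$. By \eqref{eq:disjoint} we have $\Mat_n(k) = k_i \otimes_{K_i} \cD$, so the $k_i$-span of the division algebra $D \cap D'$ is $\widehat D \cap \widehat{D'}$. This span contains the frame of $g$. Hence, if $x \in D$ centralizes $D \cap D'$, then $g x g^{-1}$ is diagonal, and Proposition~\ref{prop:irrational} gives $x \in K \cap D = K_i$. By the double centralizer theorem we have $D \cap D' = D$. Therefore $D = D'$.
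\end{proof}

\section{Entropy and homogeneous subsets}\label{sec:entropy}

For a non-empty compact set $W \subset X$, let $\kappa_m(W)$ be the number of $B_m$-orbits that meet $W$. We define the \textbf{transverse dimension} of $W$ as
$$\tdim W = \limsup_{m \to \infty} \frac{\log_q \kappa_m(W)}{m}.$$
Lower bounds will be obtained as follows. The stabilizer $\Lambda_y$ in $B_1$ of a point $y \in X$ is finite. For $u \in B_1$, the set of those $u' \in B_1$ with $u'y \in B_m u y$ is $B_m u \Lambda_y$, which is a union of at most $|\Lambda_y|$ cosets of $B_m$. Consequently, for any subgroup $V \leq B_1$ with $Vy \subset W$, we have
\begin{equation}\label{eq:index}
[V : V \cap B_m] \leq |\Lambda_y| \, \kappa_m(W).
\end{equation}

\begin{lem}\label{lem:dim}
Let $D$ be a $K_i$-form that is a division algebra. Then $\tdim Y(D) \leq 2n^2/N_i$. Moreover, if $W \subset X$ is a compact open set meeting $Y(D)$, then $\tdim (W \cap Y(D)) \geq 1/N_i$.
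\end{lem}

\begin{proof}
Write $Y(D) = A_0 C g \Omega \Gamma/\Gamma$ as in Lemma~\ref{lem:Y}(ii). The field $K_{i,v}$ has residue field $F$, and its uniformizers have valuation $N_i$ in $K_v$. Since $\widehat D$ is a free $k_i$-module of rank $n^2$, its compact subset $\Omega$ meets at most $c_1 q^{|S| n^2 m/N_i}$ additive cosets of $\varpi^m \Mat_n(O)$, for some constant $c_1$. Let $h, h' \in \Omega$ lie in the same coset, and let $a \in C$. For large $m$, the element
$$(a g h')(a g h)^{-1} = 1 + a g (h' - h) h^{-1} g^{-1} a^{-1}$$
belongs to $B_{m - c_2}$, where $c_2$ depends only on $C$, $g$ and $\Omega$. As $A_0 \leq B_{m-c_2}$ and $|S| \leq 2$, this gives the upper bound.

For the lower bound, choose $g \in Z(D)$ with $g\Gamma \in W$. The frame of $g$ lies in $\widehat D \cong \Mat_n(k_i)$. Hence there is a non-zero $z \in K_\infty$ such that $g H(D) g^{-1}$ contains all the elementary matrices whose $(1,2)$-entry lies in $z K_{i,\infty}$. Let $V \leq B_1$ be a compact open subgroup of this group of elementary matrices, small enough to ensure that $V g\Gamma \subset W$. The index $[V : V \cap B_m]$ is bounded below by a positive multiple of $q^{m/N_i}$, and we conclude by \eqref{eq:index}.
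\end{proof}

An element of $A$ is \textbf{regular} if, at each place of $S$, its diagonal entries have pairwise distinct valuations. Every cocompact closed subgroup of $A$ contains regular elements, since its image in $A/A_0 \cong \ZZ^\rho$ has finite index.

\begin{lem}\label{lem:escape}
Let $a \in A$ be regular. There is an integer $c \geq 1$ such that for all $j \geq 1$ and all $u \in B_{j+c} \setminus A$, some conjugate of $u$ by a power of $a$ lies in $B_j \setminus B_{j+c}$.
\end{lem}

\begin{proof}
Conjugation by $a$ fixes the diagonal entries. At each place, it shifts the valuation of each off-diagonal entry by a fixed non-zero integer. Let $c$ bound the absolute values of these integers. The least valuation of an off-diagonal entry of $a^\tau u a^{-\tau}$ is at least $j + c$ for $\tau = 0$, it is unbounded below as $\tau$ ranges over $\ZZ$, and it varies by at most $c$ at each step. It therefore takes a value in the interval $[j, j+c)$.
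\end{proof}

\begin{prop}\label{prop:limit}
The limit set $Y$ of any tower satisfies assertions (i), (ii) and (iii) of Theorem~\ref{thm:main}.
\end{prop}

\begin{proof}
Assertion (i) is Corollary~\ref{cor:free}. For the other two, note that $\tdim Y = 0$ by Lemma~\ref{lem:dim}.

(ii) Let $U_j$ be the kernel of reduction modulo $\varpi^j$ on $\SL_n(O)$, so that $B_j = A_0 U_j$. Given $a \in A$, choose $c \geq 1$ such that $a U_{j+c} a^{-1} \leq U_j$ for all $j \geq 1$. Fix $j$, let $T \geq 1$, and put $m = j + cT$. The subgroup $V = (A_0 \cap U_j) U_m$ has index at most $[A_0 : A_0 \cap U_j]$ in $B_m$, and $a^\tau V a^{-\tau} \leq U_j$ for $0 \leq \tau \leq T$. Thus $Y$ is covered by $[A_0 : A_0 \cap U_j] \, \kappa_{j+cT}(Y)$ orbits of $V$, and two points in the same $V$-orbit stay $U_j$-close under $T$ iterations of $a$. This number grows subexponentially with $T$. Since $j$ is arbitrary, the entropy of $a$ on $Y$ is zero.

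(iii) Suppose that $\Sigma y \subset Y$ is a closed orbit, and that $A' = A \cap \Sigma$ is cocompact in $A$. We claim that $\Sigma \cap B_m \leq A$ for some $m$. Otherwise, we may apply Lemma~\ref{lem:escape} to a regular element of $A'$, and obtain $[\Sigma \cap B_j : \Sigma \cap B_{j+c}] \geq 2$ for all $j \geq 1$. Then $[\Sigma \cap B_1 : \Sigma \cap B_m]$ grows exponentially with $m$. In view of \eqref{eq:index}, this contradicts $\tdim Y = 0$.

By the claim, the subgroup $A'$ is open in $\Sigma$. The orbit $\Sigma y$ is compact, hence homeomorphic to the quotient of $\Sigma$ by the stabilizer of $y$. It is thus partitioned into open $A'$-orbits, each of which must be compact. By (i), the stabilizer of $y$ in $A'$ is finite. It follows that $A'$ is compact, and hence so is $A$. This is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to consider a non-empty compact open set $W \subset X$. Call an admissible form $D$ \emph{good} if $Y(D)$ meets $W$. Admissibility is preserved by conjugation. Hence Lemma~\ref{lem:first} and Lemma~\ref{lem:Y}(iii), applied to the $K_0$-form $\cD$, provide a good $K_1$-form.

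Let $D$ be a good $K_i$-form. By Proposition~\ref{prop:descent} and Lemma~\ref{lem:Y}(iii), it contains a good $K_{i+1}$-form $D'$. By Lemma~\ref{lem:dim} and \eqref{eq:ell}, we have
$$\tdim Y(D') \leq \frac{2n^2}{\ell N_i} < \frac{1}{N_i} \leq \tdim (W \cap Y(D)).$$
Therefore $(W \cap Y(D)) \setminus Y(D')$ is a non-empty open subset of $Y(D)$. A second application of Lemma~\ref{lem:Y}(iii) yields a good $K_{i+1}$-form $D'' \subset D$ with $Y(D'') \neq Y(D')$.

Repeating this step, we obtain a binary tree of good forms. Each infinite branch is a tower, whose limit set meets $W$ by compactness. These limit sets satisfy (i), (ii) and (iii) by Proposition~\ref{prop:limit}, and they are pairwise disjoint by Corollary~\ref{cor:disjoint}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measures}]
Let $Y$ be one of the sets afforded by Theorem~\ref{thm:main}. It contains a compact minimal set, which is not an $A$-orbit by (iii). Since $A$ is abelian, the set $Y$ also carries an ergodic $A$-invariant probability measure. Suppose that this measure is the average of the $A$-translates of a homogeneous measure $\nu$ on a closed orbit $\Sigma y$, with $A/(A \cap \Sigma)$ compact. As $Y$ is $A$-invariant, we have $\nu(Y) = 1$. Hence $\Sigma y \subset Y$, contradicting (iii).
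\end{proof}

\section{Fractal flats}\label{sec:fractal}

We first show that the absence of periods can be detected at a finite resolution.

\begin{lem}\label{lem:aperiodic}
Let $Y$ be the limit set of a tower. If $m$ is large enough, then for every $y \in Y$, the tiling $\cT_y$ of resolution $m$ has no non-zero period.
\end{lem}

\begin{proof}
We claim that for some $j$, no element of $B_j \setminus A$ fixes a point of $Y$. Suppose on the contrary that $u_j \in B_j \setminus A$ fixes $g_j\Gamma \in Y$ for each $j$. After passing to a subsequence, we may assume that $g_j \to g$ with $g\Gamma \in Y$, and that $u_j \to u \in A_0$. The sequence $g_j^{-1} u_j g_j$ lies in the discrete group $\Gamma$, so it is eventually equal to $g^{-1} u g$. That matrix is scalar by Corollary~\ref{cor:free}. Hence $u_j$ is eventually scalar, which is a contradiction.

Fix a regular element $a = a_\beta$, let $c$ be as in Lemma~\ref{lem:escape}, and let $m \geq j + c$. Suppose that $\alpha$ is a period of $\cT_y$. Then $a_\alpha y = u y$ for some $u \in B_m$, and $\cT_{uy} = \cT_y$. If $u \notin A$, there is an integer $\tau$ such that $u' = a^\tau u a^{-\tau}$ lies in $B_{m-c} \setminus B_m$. The equality $\cT_{uy}(\tau\beta) = \cT_y(\tau\beta)$ means that $u' a^\tau y \in B_m a^\tau y$. Thus $a^\tau y$ is fixed by an element of $B_{m-c} \setminus B_m$, contrary to the claim. So $u \in A_0$. Now $u^{-1} a_\alpha$ fixes $y$, and Corollary~\ref{cor:free} shows that $\alpha = 0$.
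\end{proof}

We assume henceforth that $\cD$ is a division algebra, so that $K_1 = K$. Self-similarity appears when the tower is obtained by iterating a single endomorphism.

\begin{lem}\label{lem:endo}
There are an integer $e \geq 1$, a maximal order $\cO \subset \cD$ and an $F$-algebra endomorphism $\psi$ of $\cD$ such that $\psi(t) = t_{1+e}$ and $\psi(\cO) \subset \cO$.
\end{lem}

\begin{proof}
Let $j$ be the order of the permutation of $E$ induced by $\pi$. Applying Proposition~\ref{prop:descent} $j$ times, we obtain a $K_{1+j}$-form that has the same invariants as $\cD$, once $K$ is identified with $K_{1+j}$ by $t \mapsto t_{1+j}$. That identification therefore extends to an endomorphism $\psi_0$ of $\cD$.

If $\cO_0$ is an $R$-order, then so is $R\psi_0(\cO_0)$. Hence there is a sequence of maximal orders $\cO_i$ with $\psi_0(\cO_i) \subset \cO_{i+1}$. By the Jordan--Zassenhaus theorem \cite[\S26]{Rei}, the maximal orders of $\cD$ fall into finitely many conjugacy classes. So there are $i < i'$ and $x \in \cD^*$ with $x \cO_{i'} x^{-1} = \cO_i$. We set $\cO = \cO_i$, and let $\psi$ be $\psi_0^{i'-i}$ followed by conjugation by $x$.
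\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fractal}]
Let $e$, $\cO$ and $\psi$ be as in Lemma~\ref{lem:endo}, and set $d = \ell^e$. The algebra $\psi^i(\cD)$ is a $K_{1+ie}$-form. These forms belong to a tower, whose $j$-th term is $K_j \psi^i(\cD)$ for any $i$ with $1 + ie \geq j$. Its limit set $Y = \bigcap_i Y(\psi^i(\cD))$ satisfies (i), (ii) and (iii) by Proposition~\ref{prop:limit}.

The restriction of $\psi$ to $K$ extends to a continuous endomorphism $\varphi$ of $k$, which multiplies valuations by $d$ and satisfies $\varphi^i(k) = k_{1+ie}$. We let $\varphi$ act entrywise on matrices. We also extend $\psi$ to a $\varphi$-semilinear ring endomorphism of $k \otimes_K \cD = \Mat_n(k)$. This extension maps the matrix units to a system of matrix units. Hence there is $b \in \GL_n(k)$ such that $\psi(x) = b^{-1} \varphi(x) b$ for all $x$. Choose a diagonal matrix $w$ with $\det(wb) = 1$, and define
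$$\Phi \colon G \to G, \qquad g \mapsto w \varphi(g) b.$$
We have $\Phi(g\gamma) = \Phi(g)\psi(\gamma)$ and $\psi(\Gamma) \leq \Gamma$, so $\Phi$ descends to $X$. The frame of $\Phi(g)$ is the image under $\psi$ of the frame of $g$. It follows that
\begin{equation}\label{eq:attract}
\Phi^i(X) \subset Y(\psi^i(\cD)) \qquad \text{for all } i \geq 0.
\end{equation}

For $u \in G$ and $x \in X$, we have $\Phi(ux) = w \varphi(u) w^{-1} \Phi(x)$. Let $I = \{0, \dots, d-1\}^\rho$. Since $\varphi(B_m) \leq B_{dm}$, every sufficiently large $m$ satisfies
$$a_\beta w \varphi(B_m) w^{-1} a_\beta^{-1} \leq B_m \qquad \text{for all } \beta \in I.$$
Fix such an $m$, large enough for Lemma~\ref{lem:aperiodic} to apply. The colour $B_m a_\beta \Phi(x)$ then depends only on $B_m x$ and on $\beta \in I$. We denote it by $\cS(B_m x, \beta)$. As $\varphi(a_\alpha) \in A_0 a_{d\alpha}$, we obtain
$$\cT_{\Phi(x)}(d\alpha + \beta) = B_m a_\beta \Phi(a_\alpha x) = \cS(\cT_x(\alpha), \beta) \qquad \text{for all } \alpha \in \ZZ^\rho \text{ and } \beta \in I.$$
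In other words, the tiling of $\Phi(x)$ is obtained from that of $x$ by the substitution $\cS$, which has length $d$.

In particular, the restriction of $\cT_{\Phi(x)}$ to the cube $\{-1, 0\}^\rho$ is determined by the restriction of $\cT_x$ to the same cube. There are finitely many colours, so we can find $x \in X$ and $r \geq 1$ such that $\cT_x$ and $\cT_{\Phi^r(x)}$ agree on that cube. Put $x_i = \Phi^{ir}(x)$. Then $\cT_{x_i}$ and $\cT_{x_{i+1}}$ agree on $[-d^{ir}, d^{ir})^\rho$. Hence the tilings $\cT_{x_i}$ converge pointwise to a tiling $\cT$, which is invariant under the $r$-th iterate of $\cS$.

Let $y$ be an accumulation point of the sequence $(x_i)$. We have $y \in Y$ by \eqref{eq:attract}, and $\cT_y = \cT$ because the $B_m$-orbits are open. By Lemma~\ref{lem:aperiodic}, this tiling has no non-zero period.
\end{proof}

\begin{remark}
Each set $Y(D_i)$ is a union of $A$-translates of a compact orbit of a copy of $\SL_n(k_i)$, and thus supports an almost homogeneous measure. Homogeneity is lost only in the limit. The construction requires an infinite descending chain of closed subfields of finite index, which a local field of characteristic zero does not possess. It therefore says nothing about the original conjecture over $\RR$. Nor does it decide Littlewood's conjecture over $F\ls{1/t}$, which concerns the orbits of a special family of points of $X$.
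\end{remark}

\end{document}
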